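\documentclass{amsart}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mc}{mc}

\begin{document}
\title[The Torelli problem for Hitchin systems on the line]{Symplectic Cremona
transformations, middle convolution and the Torelli problem for Hitchin systems on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study holomorphic symplectic isomorphisms between moduli spaces of meromorphic
Higgs bundles on the projective line, allowing any ranks and poles of any order.
We show that in dimension at least four such an isomorphism exists only if the spectral
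data are related by Fourier transforms, M\"obius transformations, twists and scalings.
For simple poles, Katz's middle convolution takes the place of the Fourier transform,
and the moduli space determines the poles and the multiplicities of the basic spectral
type. The proof reconstructs the spectral surface from the moduli space, and finds
generators for the group of birational maps of the plane which preserve $dx\wedge dy$.
\end{abstract}
\maketitle

\section{Introduction}
Meromorphic Higgs bundles on $\PP^1$ with given rank and polar parts form a holomorphic
symplectic manifold, and quite different ranks and polar parts can lead to the same
manifold. Our problem is to decide when this happens. It is the Dolbeault side, in genus
zero, of Boalch's problem of classifying nonabelian Hodge spaces \cite{Bo}. The known
sources of coincidences are the Fourier transform, or Harnad duality \cite{AHH}, and
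Katz's middle convolution \cite{Ka,Si}. We prove that in dimension at least four there
are no others, apart from the obvious changes of variable. To state this we first recall
how the moduli spaces are described by spectral curves.

We work over $\C$. The spectral curve of a Higgs field $\Phi(x)\,dx$ is the curve
$\det(y-\Phi(x))=0$ in the plane $\C^2$, which carries the form $\Omega=dx\wedge dy$.
A \emph{model} is a smooth projective surface $S$, with a birational map to $\C^2$,
on which $\Omega$ has no zeros. We write $D_S$, or just $D$, for the divisor of poles
of $\Omega$. Blowing up a point of $D$ gives another model. Finitely many such blow-ups
separate a spectral curve from $D$, and their centres record the polar parts of $\Phi$.

A \emph{spectral system} of genus $g$ is the complete linear system $|C|$ of a smooth
connected curve $C$ of genus $g$ which lies on a model and is disjoint from $D$. We
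identify it with its pull-back to any model dominating the given one. Its members
disjoint from $D$ form an affine space $B$ of dimension $g$, and for a smooth member
$C_b$, $b\in B$, contraction with $\Omega$ is an isomorphism
\[
\kappa_b : T_bB = H^0(C_b,N_{C_b/S}) \to H^0(C_b,K_{C_b});
\]
see Lemma~\ref{l:system}.

\begin{dfn}
\label{d:hitchin}
A \emph{Hitchin system} of degree $d$ with spectral system $|C|$ is a holomorphic
symplectic manifold $(M,\omega)$ with a proper holomorphic surjection $h:M\to B$ with
connected fibres, which, over some nonempty Zariski open set $B^\circ$ of smooth members,
is the family of Picard varieties $\Pic^d(C_b)$ with the Mukai form.
\end{dfn}

This is the shape which the spectral correspondence gives to moduli spaces of parabolic
and irregular Higgs bundles whose general spectral curve becomes smooth and connected on
the model \cite{Bot,Ma,KS,Sz,DDP}. The Mukai form \cite{Mu} is defined by viewing line
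bundles on $C_b$ as sheaves on the symplectic surface $S\setminus D$. What we need to know
about it is that the fibres $M_b$, $b\in B^\circ$, are Lagrangian, and that contraction
with $\omega$ is the map
\begin{equation}
\label{e:mukai}
\kappa_b : T_bB\to H^0(C_b,K_{C_b}) = H^0(M_b,\Omega^1_{M_b});
\end{equation}
see \cite[Chapter 8]{DM}. By an \emph{isomorphism} of symplectic manifolds we mean a
biholomorphic map which preserves the forms up to a nonzero constant. It is not
assumed to be algebraic.

A birational map of $\C^2$ which multiplies $\Omega$ by a constant takes spectral systems
to spectral systems. The following maps are of this kind:
\begin{align*}
(x,y)&\mapsto (x,\,cy), && \text{a \emph{scaling}, } c\in\C^*, \\
(x,y)&\mapsto (x,\,y+r(x)), && \text{a \emph{twist}, } r\in\C(x), \\
(x,y)&\mapsto (a(x),\,y/a'(x)), && \text{a \emph{M\"obius map}, } a\in\mathrm{PGL}_2(\C), \\
(x,y)&\mapsto (y,\,-x), && \text{the \emph{Fourier transform}.}
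\end{align*}

\begin{thm}
\label{t:main}
Let $M\to B$ and $M'\to B'$ be Hitchin systems of dimension at least four. Suppose that
they are isomorphic, or just that their parts over some nonempty Zariski open subsets of
$B$ and $B'$ are isomorphic. Then a composite of scalings, twists, M\"obius maps and
Fourier transforms takes the spectral system of $M$ to that of $M'$. Conversely, if there
is such a composite and the degrees agree, then $M$ and $M'$ are isomorphic over nonempty
Zariski open subsets of $B$ and $B'$.
\end{thm}

For simple poles the answer is more explicit. A \emph{tame type} of rank $n$ consists of
distinct points $x_1,\dots,x_k\in\PP^1$ and, for each $i$, eigenvalues $\xi_{ij}\in\C$
($1\le j\le w_i$) with multiplicities $m_{i1}\ge\dots\ge m_{i,w_i}\ge1$ of sum $n$. The
eigenvalues need not be distinct. Complete the total space of
$K_{\PP^1}(x_1+\dots+x_k)$ by a section $\sigma$ at infinity. This is a model, with
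\begin{equation}
\label{e:polar}
D = 2\sigma+F_1+\dots+F_k,
\end{equation}
where $F_i$ is the fibre over $x_i$, and the residue is a coordinate on
$F_i\setminus\sigma$. Blow up in turn the points $\xi_{i1},\xi_{i2},\dots$ of the strict
transform of $F_i$. Let $e_{ij}$ be the exceptional classes and $s$ the pull-back of the
class of the zero section. If the class
\[
C = ns-\sum_{i,j} m_{ij}e_{ij}
\]
defines a spectral system, we call that system, and its Hitchin systems, \emph{tame}.
The genus is given by $2g-2=(k-2)n^2-\sum m_{ij}^2$. The type is \emph{basic} if
$w_i\ge2$ for all $i$ and
\begin{equation}
\label{e:basic}
m_{11}+\dots+m_{k1}\le (k-2)n.
\end{equation}
A twist is \emph{logarithmic} if $r(x)\,dx$ has only simple poles on $\PP^1$.
For $\mu\in\C^*$, \emph{middle convolution} is the map
\[
\mc_\mu:(x,y)\mapsto(x+\mu/y,\;y).
\]
It is conjugate to a twist under the Fourier transform.

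\begin{thm}
\label{t:tame}
Every tame spectral system of genus at least two can be brought to basic type by M\"obius
maps, logarithmic twists and middle convolutions. If the isomorphic Hitchin systems in
Theorem~\ref{t:main} are both tame, then the following hold.
\begin{itemize}
\item[(i)] The composite can be formed from scalings, M\"obius maps, logarithmic twists and
middle convolutions.
\item[(ii)] If both types are basic, then $n'=n$ and $k'=k$, and after renumbering the
poles there is $a\in\mathrm{PGL}_2(\C)$ with $x'_i=a(x_i)$ and $m'_{ij}=m_{ij}$ for
all $i,j$.
\item[(iii)] If moreover \eqref{e:basic} is strict, then after renumbering eigenvalues of
equal multiplicity, $\xi'_{ij}=c\,\xi_{ij}+t_i$ for some $c\in\C^*$ and some $t_i\in\C$
of sum zero.
\end{itemize}
\end{thm}

Thus the lists of basic spectral types of a given dimension, such as those of Oshima
\cite{Os}, contain no hidden repetitions among their Hitchin systems.

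Theorem~\ref{t:main} is a combination of two results. The first is proved in
Section~\ref{s:recon}, after we have shown in Section~\ref{s:polar} that an isomorphism
has to respect the polarizations of the fibres.

\begin{thm}
\label{t:recon}
If $M$ and $M'$ are isomorphic as in Theorem~\ref{t:main}, then there is a birational map
of $\C^2$ which multiplies $\Omega$ by a constant and takes the spectral system of $M$ to
that of $M'$.
\end{thm}

The second, proved in Section~\ref{s:cremona}, is a Noether--Castelnuovo theorem for the
form $\Omega$.

\begin{thm}
\label{t:cremona}
The group of birational maps of $\C^2$ which preserve $dx\wedge dy$ is generated by the
twists, the M\"obius maps and the Fourier transform.
\end{thm}

Theorem~\ref{t:tame} is deduced from Theorem~\ref{t:recon} in Section~\ref{s:tame}.

Torelli theorems for Higgs bundles on curves of higher genus were proved by Biswas and
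G\'omez \cite{BG} and, in the parabolic case, by Biswas, G\'omez and Logares \cite{BGL}.
The latter paper is the closest to ours. Like us it uses Hurtubise's idea \cite{Hu} of
recovering a surface from the null foliation of a $2$-form on the family of spectral
curves. On $\PP^1$ not even the rank is an invariant, because the surface has many rulings.
The description of the Fourier transform and middle convolution as changes of ruling on an
anticanonical rational surface is due to Rains \cite{Ra}. That middle convolution is a
reflection for a star-shaped root system is due to Crawley-Boevey \cite{CB} and to
Crawley-Boevey and Shaw \cite{CBS}, and we use this to prove uniqueness of the basic type.
Blanc \cite{Bl} found generators for the group preserving $dx\wedge dy/xy$. Our proof of
Theorem~\ref{t:cremona} is a version for pencils of the reduction algorithms of Katz
\cite{Ka} and Arinkin \cite{Ar}.

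We prove nothing about systems of dimension two, about biholomorphic maps which do not
respect the symplectic forms, or about isomorphisms between the corresponding character
varieties.

\section{Spectral systems}
\label{s:spectral}
If $\pi$ is the blow-up of a point of a model, with exceptional curve $E$, then the divisor
of $\Omega$ on the blow-up is $E-\pi^*D$. So the blow-up is a model if and only if the
point lies on $D$. Any smooth surface dominated by a model is a model.

\begin{lem}
\label{l:common}
Any two models $S$ and $S'$ are dominated by a third. It is obtained from each of them by
successively blowing up points of the polar divisor.
\end{lem}

\begin{proof}
If the map $S\dashrightarrow S'$ is not defined at $p$, then its inverse contracts some
curve of $S'$ to $p$. Were $\Omega$ regular at $p$, it would vanish along this curve. So
$p\in D_S$, and the blow-up at $p$ is a model. Repeating this resolves the map. The last
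assertion follows from the remark above.
\end{proof}

\begin{lem}
\label{l:system}
Let $P=|C|$ be a spectral system of genus $g\ge1$ on a model $S$. Then $P$ has dimension
$g$, and its members which meet $D$ form a hyperplane. Let $C_b$ be a smooth member
outside this hyperplane. Then $C_b$ is connected and $\kappa_b$ is an isomorphism. The
system has no base points, and the morphism $u:S\to P^\vee$ which it defines restricts to
the canonical map of $C_b$.
\end{lem}

\begin{proof}
We have $H^1(\cO_S)=0$, since $S$ is rational. As $C$ is connected this gives
$H^1(\cO_S(-C))=0$, so every member is connected. The form $\Omega$ is symplectic along
$C_b$, so it identifies $\cO_{C_b}(C_b)$ with $K_{C_b}$, and there is an exact sequence
\[
0\to\C\to H^0(\cO_S(C))\to H^0(K_{C_b})\to0.
\]
This proves everything except the statement about $D$. Now $D$ is connected, because
$H^1(\cO_S(-D))=H^1(K_S)=0$, and the section defining $C$ trivializes $\cO_S(C)$ on
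$D_{\mathrm{red}}$. So every section is constant on $D_{\mathrm{red}}$, and its divisor meets
$D$ exactly when this constant is zero.
\end{proof}

For $p\in S$ we write $H_p\subset P$ for the hyperplane of curves through $p$. It
corresponds to the point $u(p)$ of $P^\vee$.

\section{Polarizations}
\label{s:polar}
The next lemma belongs to a circle of results going back to Severi; compare \cite{CG}.
We give a proof, since $u$ need not be birational onto its image.

\begin{lem}
\label{l:monodromy}
Let $g\ge2$, let $V\subseteq B$ be a nonempty Zariski open set of smooth members, and let
$b\in V$. Every $\pi_1(V)$-invariant bilinear form on $H_1(C_b,\Q)$ is a multiple of the
intersection form.
\end{lem}

\begin{proof}
Let
\[
Y=\{(p,q,c)\in S\times S\times P : p,q\in C_c\}.
\]
Let $Y_V$ be the open part lying over $V$. It is smooth and irreducible, and projective over
$V$ with fibres $C_c\times C_c$. Let $Y^\circ$ be the open part where $u(p)\ne u(q)$. It is
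a $\PP^{g-2}$-bundle, with fibres $H_p\cap H_q$, over an open subset of $S\times S$. In
particular $Y_V$ is rational, so the second cohomology of a smooth compactification of $Y_V$
is spanned by divisor classes. By the global invariant cycle theorem
\cite[Th\'eor\`eme 4.1.1]{De}, the invariant part of $H^2(C_b\times C_b,\Q)$ is the image of
this cohomology group. It is therefore spanned by restrictions of line bundles on $Y_V$.

Since $S$ is rational, $\Pic Y^\circ$ is generated by pull-backs from $P$ and from the two
copies of $S$. Hence $\Pic Y_V$ is generated by these pull-backs and by the divisors
contained in $Y_V\setminus Y^\circ$. On $C_b\times C_b$ the pull-backs have zero component in
$H^1\otimes H^1$. By Lemma~\ref{l:system}, the set $Y_V\setminus Y^\circ$ meets
$C_b\times C_b$ in the diagonal, together with the graph of the hyperelliptic involution if
there is one. These act on $H^1(C_b,\Q)$ as $1$ and $-1$. So the invariant part of
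$H^1\otimes H^1$ has dimension one.
\end{proof}

Now let $M$ and $M'$ be as in Theorem~\ref{t:main}. They have the same genus $g\ge2$.
Let $\Theta:h^{-1}(V)\to h'^{-1}(V')$ be an isomorphism, with $V$ and $V'$ Zariski open.
For an open set $W\subseteq B^\circ$ we write $\cC_W\subset W\times S$ for the family of
curves over $W$, and we use primes for the objects attached to $M'$.

\begin{lem}
\label{l:curves}
There are a ball $W\subseteq B^\circ$, an open holomorphic embedding
$\theta:W\to B'^\circ$, an isomorphism of families $\psi:\cC_W\to\cC'_{\theta(W)}$ covering
$\theta$, and a constant $c\in\C^*$, such that
\begin{equation}
\label{e:kappa}
\psi_b^*\,\kappa'_{\theta(b)}(d\theta(v)) = c\,\kappa_b(v)
\qquad (b\in W,\ v\in T_bB).
\end{equation}
\end{lem}

\begin{proof}
Since $B$ and $B'$ are affine spaces, the fibres of $h$ and $h'$ are the maximal compact
connected analytic subsets. So $\Theta$ covers a bijection $\theta:V\to V'$. On
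$V\cap B^\circ$ this is holomorphic, as $h$ has local sections there, and hence it is an open
embedding. The set $V_1$ of $b\in V\cap B^\circ$ with $\theta(b)\in B'^\circ$ is the complement
of a proper analytic subset, so $\pi_1(V_1)$ maps onto $\pi_1(V\cap B^\circ)$.

Over $V_1$, the map $\Theta$ gives an isomorphism of local systems
\[
\Theta_*:H_1(C_b,\Z)=H_1(M_b,\Z)\to H_1(M'_{\theta(b)},\Z)=H_1(C'_{\theta(b)},\Z)
\]
which respects the Hodge structures. By Lemma~\ref{l:monodromy} it multiplies the
intersection form by a rational number. Both forms are principal polarizations, so this
number is $1$. By Torelli's theorem there is, for each $b\in V_1$, an isomorphism
$C_b\to C'_{\theta(b)}$ inducing $\pm\Theta_*$.

Take a ball $W\subseteq V_1$ and mark the two families over it. We get two holomorphic maps
from $W$ to Teichm\"uller space. At each point of $W$ they differ by a mapping class which
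induces $\pm\Theta_*$. There are countably many mapping classes, and the locus where a given
one works is analytic, so one of them works on all of $W$. The universal property of the
Teichm\"uller curve now gives $\psi$, inducing $\Theta_*$ up to a fixed sign. Finally
\eqref{e:kappa} follows from \eqref{e:mukai}, since $\Theta^*\omega'$ is a constant multiple
of $\omega$ and a holomorphic $1$-form is determined by its periods.
\end{proof}

\section{Reconstruction of the surface}
\label{s:recon}
Here we prove Theorem~\ref{t:recon}, starting from the data in Lemma~\ref{l:curves}. Let
$e:\cC_W\to S$ be the projection, and let $e':\cC_W\to S'$ be the composite of $\psi$ with
the projection to $S'$. Both are submersions, because the linear systems have no base
points. Put
\[
\eta=e^*\Omega,\qquad \eta'=e'^*\Omega.
\]
Contracting $\eta$ with a lift of $v\in T_bB$ and restricting to $C_b$ gives $\kappa_b(v)$.
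We shall use that a holomorphic $2$-form on $\cC_W$ whose contraction with every vertical
vector vanishes is pulled back from $W$. This holds because its coefficients are
holomorphic functions, and so are constant on the compact fibres.

\begin{lem}
\label{l:forms}
We have $\eta'=c\,\eta$.
\end{lem}

\begin{proof}
By \eqref{e:kappa}, the form $\beta=\eta'-c\eta$ is pulled back from $W$.

Suppose first that $g\ge3$. Both $\eta$ and $\eta'$ come from surfaces, so their squares
vanish, and $2c\,\eta\wedge\beta+\beta\wedge\beta=0$. Contracting with a nonzero vertical
vector $t$ at a point $p\in C_b$ gives $(\iota_t\eta)\wedge\beta=0$. Up to sign,
$\iota_t\eta$ is the covector $v\mapsto\kappa_b(v)(t)$ on $T_bB$. As $p$ varies these
covectors span $T_b^*B$, which has dimension at least three. Thus $\beta=0$.

Now suppose that $g=2$, and let $j$ be the hyperelliptic involution of $\cC_W$. It acts as
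$-1$ on $H^0(K_{C_b})$, so $\beta_0=j^*\eta+\eta$ is pulled back from $W$. Take distinct
conjugate points $p,q$ on $C_b$. Then $u(p)=u(q)$, so $H_p=H_q$, and $p$ and $q$ are
conjugate on every curve in $H_p\cap W$. Hence $j$ maps $(H_p\cap W)\times\{p\}$ to
$(H_p\cap W)\times\{q\}$. Both of these curves are contracted by $e$, so a tangent vector to
the first is in the kernels of $\eta$ and $j^*\eta$. It follows that $\beta_0$ has nonzero
kernel on the plane $T_bB$, and so $\beta_0=0$.

Thus $j^*\eta=-\eta$. In the same way $j^*\eta'=-\eta'$, since $\psi$ commutes with the
hyperelliptic involutions. Therefore $\beta=j^*\beta=-\beta$.
\end{proof}

The kernels of $\eta$ and $\eta'$ are those of $de$ and $de'$, so these agree. The fibres
$(H_p\cap W)\times\{p\}$ of $e$ are connected, as $W$ is a ball. Consequently
$e'=\phi\circ e$ for a holomorphic map $\phi:N\to S'$ on the connected open set
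$N=e(\cC_W)$. It satisfies
\begin{equation}
\label{e:phi}
\phi^*\Omega=c\,\Omega,\qquad \phi|_{C_b}=\psi_b,\qquad
\theta(H_p\cap W)\subseteq H'_{\phi(p)}.
\end{equation}

\begin{lem}
\label{l:linear}
The map $\theta$ is the restriction of a projective isomorphism $P\to P'$.
\end{lem}

\begin{proof}
Let $b\in W$, and let $v\in T_bB$ be such that $\kappa_b(v)$ has distinct zeros
$p_1,\dots,p_{2g-2}$. They are the base points of the pencil $\ell$ through $b$ in the
direction $v$. So $\ell\subseteq H_{p_i}$ for all $i$, and by \eqref{e:phi} the image of
$\ell\cap W$ lies in the linear space $\bigcap_i H'_{\psi_b(p_i)}$. The tangent space to this
at $\theta(b)$ consists of the $1$-forms on $C'_{\theta(b)}$ vanishing at $2g-2$ given points,
so it has dimension at most one. Thus $\theta$ maps $\ell\cap W$ into a line.

Such $v$ are dense, so by continuity the same is true for every line. An injective
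holomorphic map with this property, on a ball of dimension at least two, is projective. This
is the local form of the fundamental theorem of projective geometry; see \cite{Sh}.
\end{proof}

\begin{lem}
The map $\phi$ is the restriction of a birational map $S\dashrightarrow S'$.
\end{lem}

\begin{proof}
Identify $P$ with $P'$ by Lemma~\ref{l:linear}. Then \eqref{e:phi} gives $u'\circ\phi=u$ on
$N$. So the graph of $\phi$, which is a connected manifold, lies in an irreducible
component $\Gamma$ of the projective variety
\[
\{(p,p')\in S\times S' : u(p)=u'(p')\}.
\]
Since $C^2=2g-2>0$, the maps $u$ and $u'$ are generically finite onto their images. These
images are the same surface, and $\Gamma$ dominates it, so $\Gamma$ is a surface.

By Bertini's theorem, the inverse image in $\Gamma$ of the hyperplane of $P^\vee$ given by a
general $b\in W$ is an irreducible curve. It contains the graph of $\psi_b$, and so is equal
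to it. But it is also the whole inverse image of $C_b$, and the whole inverse image of
$C'_b$. Thus a general point of $S$, or of $S'$, has exactly one preimage in $\Gamma$.
\end{proof}

Regarded as a birational map of $\C^2$, the map $\phi$ multiplies $\Omega$ by $c$ and takes
$C_b$ to $C'_b$. Use it to view $S'$ as a model of the first plane. On a model dominating $S$
and $S'$, as in Lemma~\ref{l:common}, these two curves have the same pull-back, since they
avoid all centres of blow-ups. So the spectral systems agree, and Theorem~\ref{t:recon} is
proved.

\section{Symplectic Cremona transformations}
\label{s:cremona}
We now prove Theorem~\ref{t:cremona}. Let $G$ be the group generated by the twists, the
M\"obius maps and the Fourier transform. Let $\phi=(X,Y)$ be a birational map with
$dX\wedge dY=\Omega$, and let $n$ be the degree of the rational map $(x,X)$ of the plane,
taken to be zero if the map is not dominant. We use induction on $n$.

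If $n=0$ then $X$ is a function of $x$. Its general level set is irreducible, so $X=a(x)$
with $a\in\mathrm{PGL}_2(\C)$. Then $\partial Y/\partial y=1/a'(x)$, and $\phi\in G$.

So suppose that $n>0$. It suffices to find $\chi\in G$ whose first coordinate $z$ is such
that $(z,X)$ has degree less than $n$, for then $\phi\chi^{-1}\in G$ by induction.

Let $\Lambda$ be the pencil of level curves of $X$, and let $L$ be a general member. The
surface $\PP^1\times\PP^1$ with coordinates $X,Y$ is a model, with double poles along
$X=\infty$ and $Y=\infty$. On any model dominating it, $L^2=0$, and $L$ meets $D$ at a single
point, transversally on a component of multiplicity two. By Lemma~\ref{l:common}, on an
arbitrary model all base points of $\Lambda$, including the infinitely near ones, lie on the
polar divisors.

We consider models $T$ on which $x$ defines a $\PP^1$-bundle. The polar divisor of such a
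model has the form \eqref{e:polar}, where $\sigma$ is the section $y=\infty$, but now $k\ge0$
and the fibres $F_i$ may be repeated. Let $F$ be the class of a fibre, so that $L\cdot F=n$,
and put $\nu=L\cdot\sigma$. Adjunction gives $\sigma^2=2-k$, and so on $T$ we have
\begin{equation}
\label{e:square}
L^2=2n\nu+(k-2)n^2.
\end{equation}
An elementary transformation centred at a point $p\in D$ gives another model of this kind.
Let $m$ be the multiplicity of $L$ at $p$. If $p\notin\sigma$, then the coefficient in $D$ of
the fibre through $p$ drops by one, and $\nu$ becomes $\nu+n-m$. If $p\in\sigma$, then the
coefficient rises by one, and $\nu$ becomes $\nu-m$. In both cases $L^2$ changes by
$n(n-2m)$.

\begin{lem}
\label{l:reduce}
The model $T$ can be chosen so that either
\begin{itemize}
\item[(a)] $D=2\sigma+2F_1$ and $\nu<n$, or
\item[(b)] $D=2\sigma$ and $\nu<2n$.
\end{itemize}
\end{lem}

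\begin{proof}
Choose $T$ with $L^2\ge0$ as small as possible. Then every base point of $\Lambda$ has
multiplicity at most $n/2$. Let $a_i$ be a base point of greatest multiplicity on $F_i$, and
let $m_i$ be its multiplicity. If $F_i$ has no base point, let $a_i$ be any point of
$F_i\setminus\sigma$ and let $m_i=0$. For repeated fibres we make the same choice.

For a base point $p\in T$ of multiplicity $m_p$, let $\Sigma_p$ be the sum of the
multiplicities of $p$ and of the base points infinitely near to it. Blowing up a base point
lowers the local intersection number of $L$ with the polar divisor by the multiplicity of
that point. So
\[
\Sigma_p\le(L\cdot D)_p,\qquad \sum_p\Sigma_p=L\cdot D-2.
\]
Now $L^2$ is the sum of the squares of all the multiplicities, and a point infinitely near to
$p$ has multiplicity at most $m_p$. Hence
\[
L^2\le\sum_p m_p\Sigma_p
\le\sum_p m_p\Bigl(2(L\cdot\sigma)_p+\sum_i(L\cdot F_i)_p\Bigr)
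\le n\nu+n\sum_i m_i.
\]

Suppose that equality holds throughout. Then $\Sigma_p=(L\cdot D)_p$ for all $p$, so $L$ meets
$D$ at a point which is not a base point. By the last equality this point is not on $\sigma$,
and it lies on a fibre $F_i$ without base points. As noted above there is only one such
point, it is a transversal intersection, and $F_i$ has multiplicity two in $D$. Thus
$n=L\cdot F_i=1$. Then there are no base points at all, and $2=L\cdot D=2\nu+k$ shows that (a)
holds.

We may therefore assume that the inequality is strict. By \eqref{e:square} it reads
\begin{equation}
\label{e:katz}
\nu+(k-2)n<m_1+\dots+m_k.
\end{equation}

Suppose that the $F_i$ are distinct. At most one of the $a_i$ is on $\sigma$. For if $a_1$ and
$a_2$ were, then $m_1+m_2\le\nu$, and \eqref{e:katz} would give $(k-2)n<(k-2)n/2$ with
$k\ge2$. Perform the elementary transformations at all the $a_i$. If none of them is on
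$\sigma$, we reach $D=2\sigma$, and $\nu$ becomes $\nu+kn-\sum m_i<2n$. If one of them is on
$\sigma$, we reach a double fibre, and $\nu$ becomes $\nu+(k-1)n-\sum m_i<n$.

Suppose instead that $F_1=F_2$. Since $m_i\le n/2$, the inequality \eqref{e:katz} forces
$k\le3$. If $k=2$ it gives $\nu<n$, and (a) holds. If $k=3$ it gives $m_3>\nu$. Then
$a_3\notin\sigma$, and the elementary transformation at $a_3$ leaves a double fibre and
replaces $\nu$ by $\nu+n-m_3<n$.
\end{proof}

In case (a) we have $\sigma^2=0$, so $T\cong\PP^1\times\PP^1$. After a M\"obius map, $F_1$ is
the fibre $x=\infty$. Let $z$ be a coordinate for the second ruling with its pole along
$\sigma$. The forms $\Omega$ and $dx\wedge dz$ have the same divisor, so we may scale $z$ to
make them equal. Then $z=y+r(x)$. Thus $z$ is the first coordinate of a twist followed by the
Fourier transform, and $(z,X)$ has degree $L\cdot\sigma=\nu<n$.

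In case (b) we have $\sigma^2=2$, so $T$ is $\PP^1\times\PP^1$ or the Hirzebruch surface with a
section $\sigma-2F$ of square $-2$. The latter is excluded, as $L\cdot(\sigma-2F)<0$. So
$\sigma$ is the diagonal $z=x$ for a suitable coordinate $z$ for the second ruling. Comparing
divisors, $\Omega=dx\wedge dw$ with $w=\mu/(z-x)$ for some $\mu\in\C^*$. Then $w=y+r(x)$ and
$z=x+\mu/w$. Thus $z$ is the first coordinate of a twist followed by $\mc_\mu\in G$, and
$(z,X)$ has degree $L\cdot(\sigma-F)=\nu-n<n$. This proves Theorem~\ref{t:cremona}.

The first part of Theorem~\ref{t:main} follows, since the map given by Theorem~\ref{t:recon}
preserves $\Omega$ after it is composed with a scaling. For the converse, the two spectral
systems become one linear system on one surface, and the two forms on that surface are
proportional. So over $B^\circ\cap B'^\circ$ the families of Picard varieties coincide, and
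their Mukai forms are proportional.

\section{Middle convolution}
\label{s:tame}
It remains to prove Theorem~\ref{t:tame}. Call a model \emph{tame} if its polar divisor is
$2\sigma+F_1+\dots+F_k$, where all components are smooth rational curves, the $F_i$ are
disjoint, and each $F_i$ meets $\sigma$ transversally in one point. The model attached to a
tame type is tame. So is the blow-up of a tame model at a point lying on exactly one
component of $D$.

\begin{lem}
\label{l:tamecommon}
If a spectral system of genus at least two is defined on two tame models $S$ and $S'$, then
some tame model with $k\ge3$ dominates both.
\end{lem}

\begin{proof}
The Stein factorization of $u$ gives a birational morphism from $S$ to a normal surface
$\overline S$, which contracts exactly the curves disjoint from $C$. By
Lemma~\ref{l:common}, the surface $\overline S$ depends only on the spectral system. Let $E$
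be a contracted curve not contained in $D$. Then $E^2<0$ and $K_S\cdot E=-D\cdot E\le0$. By
adjunction, $E$ is a $(-2)$-curve disjoint from $D$ or a $(-1)$-curve with $D\cdot E=1$.

Contract curves of the second kind, and components $F_i$ of square $-1$, for as long as this is
possible. Each step is the inverse of a blow-up at a point on exactly one component of the
polar divisor. The result is a tame model $S_0$, on which $D$ is a connected component of the
exceptional locus over $\overline S$.

At least three of the $F_i$ survive on $S_0$. Otherwise $D$ would be a chain of smooth rational
curves, and its image would be a smooth point or a cyclic quotient singularity. A $2$-form
which is regular on a punctured neighbourhood of such a point has no poles on a resolution,
whereas $\Omega$ has poles along $D$.

So $D_{\mathrm{red}}$ has simple normal crossings, and contains no $(-1)$-curve meeting fewer
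than three other components. This means that near $D$ the surface $S_0$ is the minimal good
resolution of $\overline S$. Elsewhere it is the minimal resolution. Both are unique
\cite[Chapter V]{La}, so $S'$ leads to the same model $S_0$. Now blow up on $S_0$ all the
points, proper or infinitely near, which are blown up in $S$ or in $S'$. Each lies on exactly
one component of the polar divisor, so the resulting model is tame.
\end{proof}

Fix a tame model $Z$ with $k\ge3$, carrying a spectral system $|C|$ of genus at least two. By
a \emph{ruling} of $Z$ we mean a fibration over $\PP^1$ with general fibre $\PP^1$ which has
$\sigma$ as a section. We denote it by its fibre class $f$. Since $D\cdot f=2$, the $F_i$ lie
in fibres, over distinct points $x_i$. Contracting the components of fibres which miss $\sigma$
gives a $\PP^1$-bundle $T$ with polar divisor \eqref{e:polar}. The map $Z\to T$ is an
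isomorphism near $\sigma$, and it blows up points on the strict transforms of the $F_i$. There
is at least one such point on each $F_i$, since $F_i^2<0$ on $Z$.

The complement $T\setminus\sigma$ is an affine bundle, and contraction with $\Omega$ identifies
its bundle of translations with $K_{\PP^1}(x_1+\dots+x_k)$. This has no first cohomology, so
the affine bundle has a section. Choosing a section and a coordinate on $\PP^1$ gives
coordinates $(x,y)$ as in the definition of a tame type, with $dx\wedge dy=\Omega$. We call
them a \emph{chart} for $f$. Two charts for $f$ differ by a M\"obius map and a logarithmic
twist.

We write $\xi_{ij}$ for the residues of the centres of $Z\to T$, and $e_{ij}$ for the
exceptional classes. The group $\Pic Z$ has a basis consisting of $s=\sigma+(k-2)f$, the class
$f$, and the $e_{ij}$, with
\[
s^2=k-2,\qquad s\cdot f=1,\qquad s\cdot\sigma=0,\qquad F_i=f-\sum_j e_{ij}.
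\]
We have $C=ns-\sum m_{ij}e_{ij}$, where $n=C\cdot f$ and $m_{ij}=C\cdot e_{ij}\ge0$. So a chart
presents $|C|$ as a tame system, except that some multiplicities may be zero. These can be
omitted. A pole with only one eigenvalue of nonzero multiplicity can be removed by a
logarithmic twist.

\begin{lem}
\label{l:step}
For each $i$ choose an index $j(i)$ for which the centre is a proper point of $T$, and put
$r=s-\sum_i e_{i,j(i)}$. If $r$ is not effective, then $f+r$ is a ruling of $Z$, and a middle
convolution takes some chart for $f$ to a chart for $f+r$.
\end{lem}

\begin{proof}
Let $\mu=\sum_i\xi_{i,j(i)}$. If $\mu=0$, there is a logarithmic $1$-form with these residues,
and its graph shows that $r$ is effective. So $\mu\ne0$. Choose the chart with $x_k=\infty$ and
$\xi_{i,j(i)}=0$ for $i<k$. Then $\xi_{k,j(k)}=\mu$.

The level curves of $z=x+\mu/y$ are the graphs of the forms $\mu\,dx/(z-x)$. A general one is a
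section of $T$ which meets $\sigma$ once, so it has class $s+f$, and it passes through the $k$
chosen points. As $(s+f)^2=k$, the pencil has no other base points. So on $Z$ it is a ruling
with class $f+r$.

On its fibres, $y=\mu/(z-x)$ is a coordinate with a pole on $\sigma$ and a zero on the curve
created by blowing up the chosen point of $F_k$. That curve is disjoint from $\sigma$, and
$dz\wedge dy=\Omega$. Thus $(z,y)=\mc_\mu(x,y)$ is a chart.
\end{proof}

Suppose that $\sum_i\max_j m_{ij}>(k-2)n$. The greatest multiplicity on $F_i$ is attained at a
proper point, and for the corresponding class $r$ we have $C\cdot r<0$. Since $C$ is nef, $r$
is not effective. Lemma~\ref{l:step} now gives a chart of smaller rank $C\cdot(f+r)$. Repeating
this proves the first assertion of Theorem~\ref{t:tame}. The same argument compares two
rulings.

\begin{lem}
\label{l:connect}
Any two rulings $f$ and $f'$ of $Z$ are joined by a sequence of steps as in
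Lemma~\ref{l:step}.
\end{lem}

\begin{proof}
We use induction on $\nu=f\cdot f'$. If $\nu=0$ then $f=f'$. Otherwise write
\[
f'=\nu s+f-\sum_{i,j} c_{ij}e_{ij}.
\]
Here $c_{ij}\ge0$, and $\sum_j c_{ij}=\nu$ because $f'\cdot F_i=0$. Choose $j(i)$ so that
$c_{i,j(i)}$ is maximal and the centre is a proper point. From $f'^2=0$ we get
\[
\nu\sum_i c_{i,j(i)}\ge\sum_{i,j}c_{ij}^2=(k-2)\nu^2+2\nu.
\]
Hence $f'\cdot r=(k-2)\nu+1-\sum_i c_{i,j(i)}<0$. So $r$ is not effective, and $f+r$ is a
ruling with $(f+r)\cdot f'<\nu$.
\end{proof}

Now let $M$ and $M'$ be isomorphic tame Hitchin systems. Apply a scaling to the first type, so
that the map $\phi$ of Theorem~\ref{t:recon} preserves $\Omega$. Through $\phi$, the two tame
models carry the same spectral system. Let $Z$ be as in Lemma~\ref{l:tamecommon}. The two given
systems of coordinates are charts for rulings $f$ and $f'$ of $Z$. Passing to $Z$ changes the
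types only by adding eigenvalues of multiplicity zero, and poles at which the eigenvalue $0$
has full multiplicity. This does not affect the difference between the two sides of
\eqref{e:basic}. Part (i) of Theorem~\ref{t:tame} follows from Lemmas~\ref{l:step}
and~\ref{l:connect}.

For the other parts, number the classes $e_{ij}$ for $f$, and the classes $e'_{ij}$ for $f'$, in
order of decreasing multiplicity. The classes
\[
r_0=s-\sum_i e_{i1},\qquad r_{ij}=e_{ij}-e_{i,j+1}
\]
are linearly independent and have square $-2$. They are the simple roots of a star-shaped
diagram with centre $r_0$. Its Weyl group $\mathcal W$ acts on $\Pic Z$ by the reflections
$v\mapsto v+(v\cdot r)r$, and it fixes $\sigma$ and the $F_i$. The class $r$ in
Lemma~\ref{l:step} belongs to $\mathcal W r_0$, and its reflection takes $f$ to $f+r$.

For a fixed $i$, the $e_{ij}$ are exactly the classes $v$ which satisfy
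\[
v^2=-1,\qquad v\cdot f=v\cdot\sigma=0,\qquad v\cdot F_i=1,
\]
as one sees by expanding $v$ in the basis. So the reflection in $r$ also takes the exceptional
classes for $f$ to those for $f+r$. In particular the two rulings define the same group of
isometries. By Lemma~\ref{l:connect} there is $w\in\mathcal W$ with $f'=wf$ and
$e'_{ij}=we_{ij}$ for all $i,j$.

Suppose that both types are basic. Since
\[
C\cdot r_0=(k-2)n-\sum_i m_{i1},\qquad C\cdot r_{ij}=m_{ij}-m_{i,j+1},
\]
both $C$ and $w^{-1}C$ are nonnegative on every simple root. If a linear form and its image
under $w^{-1}$ both lie in the closed fundamental chamber of a Coxeter group, then $w$ is a
product of reflections in simple roots on which the form vanishes
\cite[Chapter V, \S4.6]{Bou}. These reflections fix $C$, so $wC=C$. Therefore
\[
n'=C\cdot wf=n,\qquad m'_{ij}=C\cdot we_{ij}=m_{ij}.
\]
The poles of the original types are those with $m_{i1}<n$. Each ruling identifies $\sigma$ with
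$\PP^1$, and takes $\sigma\cap F_i$ to the $i$th pole. Comparing the two identifications gives
$a\in\mathrm{PGL}_2(\C)$, and (ii) follows.

Finally, if \eqref{e:basic} is strict, then $w$ is a product of reflections in the $r_{ij}$, all
of which fix $f$. So $f'=f$, and the two charts differ by a M\"obius map and a logarithmic
twist. The first does not change residues. The second adds a constant $t_i$ to the residues at
$x_i$, and these constants have sum zero. It adds nothing at the extra poles, where the
eigenvalue of full multiplicity is $0$ in both charts. Together with the initial scaling, this
gives (iii).

\end{document}
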